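\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{question}{Question}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\supp}{supp}

\title{Sharp Unweighted Cut Sparsification for Graphs and Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karger proved that a random sample of the edges of a $k$-edge-connected graph preserves all cuts up to a factor $1\pm\eps$ when the sampling rate is at least of order $\log n/(\eps^2k)$. We show that, if the sample may be chosen, the logarithm is not needed. In particular, the edges of every $k$-edge-connected graph can be colored with two colors so that each color receives a $1/2\pm O(1/\sqrt k)$ fraction of every cut. This order is best possible. The result is a two-sided strengthening of the recently proved strong thin tree conjecture, and gives a new proof of it.

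The same statements hold for hypergraphs of rank $r$, with a loss polynomial in $r$, and some polynomial loss is necessary. They follow from a rounding theorem that assumes no connectivity. For any tree on the vertex set, fractional hyperedge weights in $[0,1]$ can be rounded to $\{0,1\}$ so that each cut changes by at most an $\eps$ fraction of its value, plus $\mathrm{poly}(r)/\eps$ times the number of tree edges that cross it.
\end{abstract}

\section{Introduction}

Let $H=(V,E)$ be a graph or a hypergraph on $n$ vertices, with parallel edges allowed. For $F\subseteq E$ and $S\subseteq V$, let $e_F(S)$ count the members of $F$ that meet both $S$ and $V\setminus S$. Bencz\'ur and Karger \cite{BK96} showed that the cuts of a graph can be preserved by a small set of reweighted edges. We study the case in which all the weights must be equal. Call $F$ an \emph{unweighted $\eps$ cut sparsifier of rate $p$} if
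\[
\forall S\subseteq V\qquad |e_F(S)/p-e_E(S)|\le \eps\, e_E(S).
\]

Weighted sparsifiers are well understood. Every graph has one with $O(n/\eps^2)$ edges \cite{BSS12}, and every hypergraph has one with $O(n\log n/\eps^2)$ hyperedges \cite{CKN20,LZ26}. Without weights, a small cut is an obstruction. Bansal, Svensson and Trevisan \cite{BST19} asked what kind of unweighted sparsification is possible for graphs and for hypergraphs. They obtained sparsifiers with additive error $\eps(d|S|+\mathrm{vol}(S))$, where $d$ is the average degree and $\mathrm{vol}(S)$ is the total degree of $S$. This is a relative guarantee for regular expanders, but it can be far larger than a sparse cut.

Suppose that there are no small cuts, that is, the graph is $k$-edge-connected. Then Karger's theorem \cite{Kar99} gives an unweighted sparsifier of rate $O(\log n/(\eps^2k))$. Independent sampling does need the factor $\log n$, and for $k\ll\log n$ it gives nothing, even at rate $1/2$.

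\begin{question}\label{q1}
Does every $k$-edge-connected graph have an unweighted $\eps$ cut sparsifier of rate $O(1/(\eps^2k))$, whatever the number of vertices?
\end{question}

If all edges have effective resistance $O(1/k)$, the answer is yes by the theorem of Marcus, Spielman and Srivastava \cite{MSS15}, which is now algorithmic \cite{EJ26,Kat26}. Connectivity does not imply small resistance, however. Anari and Oveis Gharan \cite{AO15} showed that the resistances cannot always be made uniformly small, even with the help of an auxiliary matrix that is dominated by the Laplacian on cuts.

A one-sided form of Question \ref{q1} has a long history. A spanning tree $T$ is \emph{$\alpha$-thin} if $e_T(S)\le\alpha e_E(S)$ for all $S$. Goddyn's conjecture, in the strong form of Asadpour et al.\ \cite{AGMOS17}, says that $k$-edge-connected graphs have $O(1/k)$-thin trees. The bound $\mathrm{poly}(\log\log n)/k$ was obtained in \cite{AO15}, and a recent manuscript of OpenAI \cite{Ope26} proves the conjecture. Thinness puts no proportional lower bound on cuts. Concerning lower bounds, Klein, Olver and Yeoh \cite{KOY26} recently showed that a $k$-edge-connected graph splits into a $(1-\eps)k$-edge-connected graph and a $\delta k$-edge-connected graph, for some $\delta=\delta(\eps)>0$.

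For hypergraphs of \emph{rank} $r$, meaning that all hyperedges have at most $r$ vertices, Kogan and Krauthgamer \cite{KK15} proved the analog of Karger's theorem with $r+\log n$ in place of $\log n$. Here the cut function is not a quadratic form, so the spectral tools above do not directly apply.

\begin{question}
Can the dependence on $n$ be removed for hypergraphs too?
\end{question}

Finally, one can return to the setting of \cite{BST19}, in which nothing is assumed about the input.

\begin{question}
Is there a notion of unweighted sparsification that is achievable for all graphs and hypergraphs, and that remains informative on sparse cuts?
\end{question}

We show that the answer to each of the three questions is yes.

\subsection{Our Results}

\subsubsection{Rounding with a connected error term}

A \emph{connector} is a nonnegatively weighted hypergraph $K$ on $V$ whose cut weight $e_K(S)$ is at least $1$ whenever $\emptyset\ne S\ne V$. Any tree on $V$ is a connector. It need not have anything to do with $H$. For $x\in\R^E$, let $e_x(S)$ be the sum of $x_e$ over the hyperedges cut by $S$.

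\begin{theorem}[Rounding]\label{th.main}
There is a constant $C_r=r^{O(1)}$ with the following property. Let $H=(V,E)$ be a hypergraph and $K$ a connector, both of rank at most $r$. For every $x\in[0,1]^E$ and $\eps\in(0,1]$ there is $F\subseteq E$ such that
\[
\forall S\subseteq V\qquad |e_F(S)-e_x(S)|\le \eps\, e_x(S)+\frac{C_r}{\eps}\,e_K(S).
\]
If all entries of $x$ equal $1/q$, where $q$ is a power of two, then $E$ can be partitioned into $q$ such sets.
\end{theorem}

For example, let $K$ be the complete graph with weights $1/(n-1)$, and let all $x_e$ equal $p=C_rn/(\eps^2|E|)$, assuming $p\le1$. We get $r^{O(1)}n/\eps^2$ hyperedges with
\[
|e_F(S)/p-e_E(S)|\le\eps\, e_E(S)+\eps\,(|E|/n)\,|S|.
\]
For fixed $r$ this is the additive guarantee of \cite{BST19} with the size of the cut in place of its volume. Other connectors give more. If $K$ is a path, the additive term depends only on the number of intervals that make up $S$.

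\subsubsection{Unweighted sparsifiers with multiplicative error}

If $H$ is $k$-edge-connected, then $H$ with weights $1/k$ is a connector. Applying Theorem \ref{th.main} with $\eps/2$ gives the following.

\begin{theorem}[Highly connected graphs and hypergraphs]\label{th.conn}
Let $H$ be a $k$-edge-connected hypergraph of rank at most $r$, let $\eps\in(0,1]$, and let $4C_r/(\eps^2k)\le p\le1$. Then $H$ has an unweighted $\eps$ cut sparsifier of rate $p$. If $1/p$ is a power of two, $E$ can be partitioned into $1/p$ such sparsifiers. In particular, some $F\subseteq E$ contains a $\frac12\pm O(\sqrt{C_r/k})$ fraction of every cut.
\end{theorem}

The order $1/\sqrt k$ cannot be improved, and $C_r$ must grow at least linearly in $r$ (Section \ref{sec.further}). Each part of the partition is connected and spanning when $\eps=1/2$. Taking a spanning tree in each part gives the strong thin tree theorem, which we do not use in our proofs.

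\begin{corollary}
Every $k$-edge-connected graph has $\Omega(k)$ edge-disjoint $O(1/k)$-thin spanning trees.
\end{corollary}

There is also a version for inputs whose connectivity varies. As in \cite{BK96,KK15}, the \emph{strength} $s_e$ is the largest edge connectivity of an induced subhypergraph that contains $e$.

\begin{theorem}[Arbitrary graphs and hypergraphs]\label{th.strength}
Every hypergraph of rank at most $r$ has a signing $\sigma\in\{\pm1\}^E$ such that
\[
\forall S\subseteq V\qquad |e_\sigma(S)|\le r^{O(1)}\sum_{e\text{ cut by }S}s_e^{-1/2}.
\]
\end{theorem}

All these results are existential. We do not obtain a polynomial time algorithm, and we have not optimized the power of $r$.

\subsubsection{Techniques}

We round a few hyperedges at a time. By a fixed-point argument, it is enough to find a step that is cheap \emph{on average} over one given distribution on cuts. The distribution defines an $\ell_1$ metric on $V$, and the connector shows that this metric has a short spanning tree. It follows that at most places and scales the metric is close to a line.

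Where the metric is far from a line, or where there are many hyperedges of the same length, we construct a nonnegative random function on cuts whose law barely changes when the cut function of a hyperedge is added to it. A balancing lemma turns this into signs. The main construction uses the ground state of a random energy function. What is left are hyperedges that lie along lines and are spread thinly over many scales. We cancel these directly, two at a time, and use much shorter hyperedges to cancel the difference between the two.

Several ingredients come from earlier work. The balancing lemma is due to Karingula and Lovett \cite{KL26}, who simplified the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26}. The symmetry behind the ground state construction was used by Basu, Kothari, Meka and Tudose \cite{BKMT26}, following Reis and Rothvoss \cite{RR26}, to get weighted sparsifiers. A multiscale analysis of a dual $\ell_1$ metric is central to \cite{AO15}, and, as far as we recall, a fixed-point argument also appears in \cite{Ope26}. Our structure lemma is in the spirit of Jones' traveling salesman theorem \cite{Jon90} and of potential arguments for light spanners \cite{CW18,BLW19}. We also use Bang's sign argument \cite{Ban51} and the bit-by-bit rounding of \cite{LSV86}.

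\section{Preliminaries}

\subsection{Notation}

Fix $r\ge2$ and a connector $K$, and write $h=e_K$. Hyperedges with one vertex are never cut, so we ignore them. For a vertex set $e$, let $a_e(S)$ be $1$ if $S$ cuts $e$ and $0$ otherwise. We write
\[
a_{uv}=a_{\{u,v\}},\qquad a_U=\sum_{e\in U}a_e,\qquad Ay=\sum_e y_ea_e .
\]
Inequalities between functions of $S$ are pointwise. The notation $O(\cdot)$ hides absolute constants, and $X\lesssim Y$ means $X\le r^{O(1)}Y$. We often use that $k^{-c/r}\log^jk\lesssim1$ for fixed $c,j>0$ and all $k\ge2$.

\subsection{Reduction to approximate signings}

\begin{theorem}\label{th.sign}
There is $C\lesssim1$ such that for all $U\subseteq E$ and $\eta>0$, some $\sigma\in\{\pm1\}^U$ satisfies $|A\sigma|\le\eta\,a_U+(C/\eta)h$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th.main} from Theorem \ref{th.sign}]
There are finitely many sets $F$, so by continuity we may assume that all $x_e$ are multiples of $2^{-J}$. Put $x^{(J)}=x$. For $j=J,\dots,1$, let $U_j$ be the set of coordinates of $x^{(j)}$ that are odd multiples of $2^{-j}$. Sign $U_j$ with $\eta_j=\eps2^{-j/2}/10$, and put $x^{(j-1)}=x^{(j)}+2^{-j}\sigma$. As $2^{-j}a_{U_j}\le Ax^{(j)}$,
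\[
|Ax^{(j-1)}-Ax^{(j)}|\le\eta_j\big(Ax^{(j)}+100Ch/\eps^2\big).
\]
So the function in parentheses changes by a factor $1\pm\eta_j$ in step $j$. Since $\sum_j\eta_j\le\eps/4$, we get $|Ax^{(0)}-Ax|\le\eps Ax+100Ch/\eps$, and $x^{(0)}\in\{0,1\}^E$.

If all $x_e=2^{-J}$, then $x^{(j)}=2^{-j}\bone_{U_j}$. In each step $-\sigma$ is as good as $\sigma$, and it keeps the complementary subset of $U_j$. The $2^J$ outcomes of these choices partition $E$.
\end{proof}

It is enough to find coefficients that are bounded away from zero.

\begin{theorem}\label{th.approx}
There are an absolute constant $c\in(0,1)$ and $C\lesssim1$ such that for all $U\subseteq E$ and $\eta>0$, some $u\in\R^U$ with $c\le|u_e|\le1$ for all $e$ satisfies $|Au|\le\eta\,a_U+(C/\eta)h$.
\end{theorem}

Theorem \ref{th.sign} follows from this by an iteration that we give in Appendix \ref{app}. Sections \ref{sec.fixed}--\ref{sec.plans} prove Theorem \ref{th.approx}.

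\subsection{Cushions}

Let $\cS$ be a finite family of subsets of $V$, and let $\TV$ denote the total variation distance between laws.

\begin{definition}
A \emph{$\tau$-cushion} for functions $b_e\in\R^{\cS}$ is a random $W\in\R^{\cS}$ with finite mean such that $W\ge0$ and $\TV(W,W+b_e)\le\tau$ for every $e$. A cushion for a set of hyperedges is a cushion for their functions $a_e$.
\end{definition}

\begin{lemma}[after {\cite[Lemma 1.4]{KL26}}]\label{lem.balance}
If $W$ is a $\frac16$-cushion for a set $G$ of hyperedges, then some $\sigma\in\{\pm1\}^G$ satisfies $|A\sigma|\le6\E W$ on $\cS$.
\end{lemma}

The proof is in Appendix \ref{app}. Note that the independent sum of $\tau$-cushions for two families is a $\tau$-cushion for their union. Also, the independent sum of a $\tau$-cushion for $(b_e)$ and a $\tau'$-cushion for $(b'_e)$ is a $(\tau+\tau')$-cushion for $(b_e+b'_e)$. We need two simple constructions.

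\begin{lemma}\label{lem.dict}
If every $b_e$ is a sum of at most $L$ distinct members of a finite family $(\varphi_i)$, then there is a $\frac1{60}$-cushion with $\E W=30L\sum_i|\varphi_i|$.
\end{lemma}

\begin{proof}
Take $W=30L\sum_i(|\varphi_i|+\xi_i\varphi_i)$ with $\xi_i$ independent and uniform in $[-1,1]$. Adding $b_e$ amounts to shifting at most $L$ of the $\xi_i$ by $1/(30L)$.
\end{proof}

\begin{lemma}\label{lem.union}
Let $j:\cS\to\{0,1,2,\dots\}$ and $Q\ge2$. Suppose that $\sum_eb_e(S)^2\le v\,j(S)$ for all $S$, and that for each $i\ge1$ the vector $(b_e(S))_e$ takes at most $Q^i$ values on $\{S:j(S)=i\}$. Then there is a $\frac1{60}$-cushion with $\E W\le O(\sqrt{v\log Q})\,j$.
\end{lemma}

\begin{proof}
Let $g_e$ be independent standard Gaussians and $s=C'\sqrt{v\log Q}\,j$. For a large constant $C'$, a union bound shows that $|\sum g_eb_e|\le s$ on all of $\cS$ with probability at least $1-\frac1{240}$. Let $W=60(s+\sum g_eb_e)$ on this event and $W=0$ otherwise. Shifting $g_e$ by $\frac1{60}$ moves its law by at most $\frac1{120}$, so $\TV(W,W+b_e)\le\frac2{240}+\frac1{120}$.
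\end{proof}

\section{From One Distribution on Cuts to All Cuts}\label{sec.fixed}

Fix a nonempty $U\subseteq E$ and let $\cS=\{S:a_U(S)\ge1\}$. Given a probability distribution $\nu$ with support $\cS$, write
\[
\|f\|=\sum_S\nu_S|f(S)|,\qquad d_e=\|a_e\|>0,\qquad d(U')=\sum_{e\in U'}d_e .
\]
We call $d_e$ the \emph{length} of $e$, and $\|\E W\|$ the \emph{cost} of a cushion $W$.

\begin{definition}
A \emph{move} is a vector $y\in\{0,\pm1\}^U$ with a distinguished \emph{leader} $e\in\supp y$. A \emph{plan} consists of a set $G\subseteq U$, a $\frac1{20}$-cushion $W$ for $G$, and a family of moves $y_j$ with disjoint supports. Its \emph{error} is the function $b=\E W+\sum_j|Ay_j|$.
\end{definition}

\begin{theorem}\label{th.plan}
There are an absolute constant $C_0\ge1$ and $C_1\lesssim1$ such that for every $\nu$ there is a plan with the following properties.
\begin{enumerate}
\item[(P1)] Every move $y$, with leader $e$, has $d(\supp y)\le C_0d_e$.
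\item[(P2)] The hyperedges that are neither in $G$ nor in a move have total length at most $d(U)/100$.
\item[(P3)] $\|b\|\le C_1\sqrt{d(U)\|h\|}$.
\end{enumerate}
\end{theorem}

We prove this in the next two sections. Here we deduce that some hyperedges can always be rounded, with the error paid for by a decrease in the bound that we are aiming at.

\begin{lemma}\label{lem.step}
There are an absolute constant $c\in(0,\frac12)$ and $C\lesssim1$ with the following property. For every $\eta>0$ there are $\eta'>0$, a nonempty $R\subseteq U$, and $y\in[-\frac13,\frac13]^U$ with $|y_e|\ge2c$ on $R$, such that
\[
|Ay|+\eta'a_{U\setminus R}+(C/\eta')h\le\eta\,a_U+(C/\eta)h\qquad\text{on }\cS .
\]
\end{lemma}

\begin{proof}
\emph{A continuous mixture of plans.} Let $\mathcal D$ be the set of distributions with all $\nu_S\ge\xi$, for a small $\xi>0$ chosen below. Consider the plan for some $\nu_i\in\mathcal D$. At every $\nu$ that is coordinatewise within a factor $1.1$ of $\nu_i$, it still satisfies (P1)--(P3) with the constants doubled. By compactness and a partition of unity, there are finitely many plans and continuous weights $\pi_i(\nu)\ge0$ with sum $1$, such that plan $i$ satisfies the doubled conditions wherever $\pi_i(\nu)>0$.

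Choose plan $i$ with probability $\pi_i(\nu)$. Let $b$ be the expected error, $p_e$ the probability that $e\in G$, and $q_e$ the probability that $e$ is a leader. These depend continuously on $\nu$. By (P1) and (P2),
\[
\sum_ed_e(1-p_e)\le d(U)/50+2C_0\sum_ed_eq_e .
\]
Hence the numbers $g_e=(p_e+2C_0q_e-0.95)_+/(2C_0+1)\in[0,1]$ satisfy $\sum_ed_eg_e\ge c_1d(U)$, where $c_1=0.03/(2C_0+1)$.

\emph{The fixed point.} Put $C=(2C_1+1)^2/c_1^2$ and $\eta'=\sqrt{C\|h\|/d(U)}$. Define a continuous map $f:\mathcal D\to\R^{\cS}$ by
\[
f(\nu)=b+\eta'(a_U-Ag)+(C/\eta')h-\eta\,a_U-(C/\eta)h .
\]
Let $\mu=\sqrt{d(U)\|h\|}$. We have $\mu\ge1$, because $a_U,h\ge1$ on $\cS$. By (P3) and the AM--GM inequality,
\[
\langle\nu,f(\nu)\rangle\le2C_1\mu+(2-c_1)\sqrt C\mu-2\sqrt C\mu\le-1 .
\]
By Brouwer's theorem, some $\nu^*$ equals the Euclidean projection of $\nu^*+f(\nu^*)$ onto $\mathcal D$. Then $\langle\nu,f(\nu^*)\rangle\le\langle\nu^*,f(\nu^*)\rangle\le-1$ for all $\nu\in\mathcal D$. Now $f\ge-M$, where $M=\max_S(\eta a_U+Ch/\eta)(S)$ does not depend on $\xi$. Take $\xi<1/(|\cS|(M+1))$. Testing with the vertex of $\mathcal D$ that is concentrated on $S$ gives
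\[
(1-\xi|\cS|)\,f(\nu^*)(S)\le-1+\xi|\cS|M\le0 .
\]
So $f(\nu^*)\le0$ on $\cS$. From now on everything is evaluated at $\nu^*$. The set $R=\{e:g_e>0\}$ is nonempty, and $a_{U\setminus R}\le a_U-Ag$. It remains to find a suitable $y$ with $|Ay|\le b$.

\emph{Carrying out the mixture.} List the moves $y_j$ of all plans of positive weight, and give each move the weight $\pi_j$ of its plan. Then $\sum_j\pi_j|y_j(e)|\le1$ for every $e$. Let $N_j=d(\supp y_j)$, and define
\[
t_j(z)=\frac1{N_j}\sum_ed_ey_j(e)z_e\in[-1,1]\qquad\text{for }z\in\{\pm1\}^U .
\]
Choose $z$ to maximize $\sum_j\pi_jN_jt_j(z)^2$, and put $y'=\sum_j\pi_jt_j(z)y_j$. Then $|y'_e|\le1$ and $|Ay'|\le\sum_j\pi_j|Ay_j|$. Flipping $z_e$ does not increase the quadratic form, which says that
\[
z_ed_ey'_e\ge\sum_j\pi_j\,d_e^2\,y_j(e)^2/N_j\ge q_ed_e/(2C_0).
\]
Let $\kappa=1/(80C_0^2)$ and $R_1=\{e\in R:|y'_e|\le\kappa\}$. For $e\in R_1$ we have $2C_0q_e\le0.05$, and so $p_e>0.9$. The cushion $W$ of the randomly chosen plan is therefore a $(0.05+0.1)$-cushion for $R_1$. Lemma \ref{lem.balance} gives signs $\sigma$ on $R_1$, extended by zero, with $|A\sigma|\le6\E W$. The vector $y=(y'+\sigma)/6$ satisfies $|Ay|\le b$, and $|y_e|\ge\kappa/6$ on $R$. Take $c=\kappa/12$.
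\end{proof}

\begin{proof}[Proof of Theorem \ref{th.approx}]
Start with $u=0$, and call $e$ alive while $|u_e|<c$. Apply Lemma \ref{lem.step} to the alive hyperedges, add $y$ to $u$, replace the current parameter by $\eta'$, and repeat. The hyperedges in $R$ stop being alive, so the process ends, and then $c\le|u_e|\le c+\frac13$ for all $e$.

Fix $S$. Write $U'$ and $\eta'$ for the current alive set and parameter. A step that starts with $a_{U'}(S)\ge1$ does not increase $|Au|+\eta'a_{U'}+(C/\eta')h$ at $S$. Once $a_{U'}(S)=0$, the value $Au(S)$ no longer changes.
\end{proof}

\section{The Structure of the Cut Metric}\label{sec.structure}

Fix $\nu$. In this section and the next, $k$ denotes the ratio $d(U)/\|h\|$, so (P3) asks for $\|b\|\lesssim d(U)/\sqrt k$. Let $B$ be a sufficiently large fixed power of $r$. If $k<B^{10}$, we get a plan by making each hyperedge a move on its own. So we assume that $k\ge B^{10}$, and we put $t_*=\lceil\log_2k\rceil$.

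\subsection{A short spanning tree}

The function $d(u,v)=\|a_{uv}\|$ is a pseudometric on $V$, in which a hyperedge $e$ has diameter at most $d_e$. Let $N(X,s)$ be the least number of balls of radius $s$ that cover $X$. The edges of auxiliary trees are called \emph{links}. The vertices of a tree of length $L$ can be covered by $1+2L/s$ balls of radius $s$. The \emph{scale} of $e$ is the power of two $\lambda$ with $\lambda/2<d_e\le\lambda$. Sums over $\lambda$ range over the scales that occur in $U$.

Let $\ell$ be the length of a minimum spanning tree of $(V,d)$. Then
\begin{equation}\label{eq.mst}
\ell\le r\|h\|=r\,d(U)/k .
\end{equation}
Indeed, let $n(s)$ count the components of the graph of pairs at distance at most $s$. If $n(s)\ge2$, each component is left by hyperedges of $K$ of total weight at least $1$. Each such hyperedge has length more than $s$ and meets at most $r$ components. So $n(s)-1$ is at most $r$ times the weight of the hyperedges of $K$ longer than $s$. Integrating over $s$ gives \eqref{eq.mst}. Also $d_e\le\ell$ for all $e$, so $\sum_\lambda\lambda\le4\ell$.

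We may assume that all links of this tree are shorter than $2^{-t_*}\lambda$ for every scale $\lambda$. To arrange this, split each $S\in\cS$ into $L$ equally likely copies. Subdivide each link $uv$ by new vertices $w_1,\dots,w_{L-1}$, putting $w_i$ on the side of $v$ in the first $i$ copies and on the side of $u$ in the others. The new links have length $d(u,v)/L$. A plan for the enlarged instance gives a plan for the original one, by averaging $W$ over the copies of each $S$. From now on we use the connector only through \eqref{eq.mst}.

\subsection{Decomposition into blocks}

Fix $U'\subseteq U$. We measure how well a pair of vertices is simulated by short hyperedges of $U'$:
\[
\err_\rho(u,v)=\min\big\{\|a_{uv}-a_Y\|:\ Y\subseteq U',\ d_e\le\rho\text{ for all }e\in Y\big\}\le d(u,v).
\]

\begin{lemma}\label{lem.structure}
Fix $U'$ and an integer $0\le t\le t_*$. There are numbers $\Delta_t(\lambda)$ with $\sum_\lambda\Delta_t(\lambda)=O((t+1)\ell)$ such that the following holds for each scale $\lambda$, where $\rho=2^{-t}\lambda$ and $\Delta=\Delta_t(\lambda)$. There are a map $v\mapsto\bar v$ on $V$ with $d(v,\bar v)\le\rho$, a partition of $V$ into \emph{good} and \emph{bad} points, and a family of trees called \emph{blocks}, with these properties.
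\begin{enumerate}
\item[(a)] For $\rho\le s\le\lambda$, the bad points can be covered by $O(\Delta/s)$ balls of radius $2s$.
\item[(b)] Each block has length $O(\lambda)$ and meets $O(1)$ other blocks. If $X$ is a nonempty set of good points of diameter at most $40\lambda$, then its image $\bar X$ lies in one block.
\item[(c)] Each block $T$ has a distinguished path, its \emph{spine}, with ends $p$ and $q$, and a number $\delta_T$. These numbers satisfy $\sum_T\delta_T=O(\Delta)$. The \emph{defect} $D_T=\sum_{f\in T}a_f-a_{pq}\ge0$, where $f$ ranges over links, has $\|D_T\|\le\delta_T$.
\item[(d)] For every subpath $I$ of the spine, with ends $u$ and $v$, we have $\sum_{f\in I}\err_\rho(f)\le\delta_T+\err_\lambda(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The potential.} Give a link the price $c_\rho=d+\frac12\err_\rho$, and add prices over sets of links. Consider a path $I$ from $u$ to $v$ of length $d(u,v)+x$. The function $\sum_{f\in I}a_f-a_{uv}$ is nonnegative and has norm $x$. Take the union of optimal sets $Y$ for the links of $I$. Dropping repeated hyperedges from a sum cannot move it away from a $0/1$-valued function. So $\err_\rho(u,v)\le\sum_{f\in I}\err_\rho(f)+x$, which gives
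\begin{equation}\label{eq.shortcut}
c_\rho(u,v)\le c_\rho(I)-x/2 .
\end{equation}
Let $\Phi(\rho)$ be the least $c_\rho$-price of a tree whose links have length at most $\rho$ and which has a vertex within $\rho$ of every point of $V$. Then $\Phi$ is nonincreasing, and $\Phi\le\frac32\ell$ in the range that we use. Put
\[
\Delta_t(\lambda)=\Phi(2^{-t}\lambda)-\Phi(2^{11}\lambda)+\lambda .
\]
The bound on $\sum_\lambda\Delta_t(\lambda)$ follows by telescoping.

Let $\Gamma$ be a tree that attains $\Phi(\rho)$, and let $\bar v$ be a vertex of $\Gamma$ nearest to $v$. Suppose that we delete some links of $\Gamma$ and add some links of length at most $2000\lambda$, and obtain a tree that comes within $2000\lambda$ of every vertex of $\Gamma$. This tree is a candidate for $\Phi(2^{11}\lambda)$, so
\begin{equation}\label{eq.exchange}
c_\rho(\text{deleted links})-c_\lambda(\text{added links})\le\Delta .
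\end{equation}

\emph{Core and arcs.} Root $\Gamma$. Its \emph{core} consists of the root and the vertices that have a descendant at tree distance at least $\lambda$. The links outside the core are \emph{hair}. Every vertex is within $2\lambda$ of its \emph{anchor}, the first core vertex on its path to the root. By \eqref{eq.exchange}, the hair has total length at most $\Delta$. Hence the core has at most $\Delta/\lambda$ leaves other than the root.

Call the root and the core vertices of core degree different from $2$ \emph{junctions}. They divide the core into $O(\Delta/\lambda)$ paths. Cut each path into \emph{arcs} of length between $200\lambda$ and $401\lambda$. A path shorter than $200\lambda$, or a core with one vertex, is a single arc. The \emph{piece} of an arc is the arc together with the hair anchored on it.

Order the core so that parents precede children. A core vertex $x$ is \emph{redundant} if some earlier core vertex $y$ has $d(x,y)\le50\lambda$ and tree distance at least $200\lambda$ from $x$. An arc is \emph{bad} if it contains a junction, or carries hair of length more than $\lambda$, or contains a redundant vertex.

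\emph{There are $O(\Delta/\lambda)$ bad arcs.} This is clear for the first two kinds. Suppose that $n_0$ arcs without junctions contain redundant vertices. Choose at least $n_0/2$ of them, no two consecutive. In each, choose a redundant $x$ with its witness $y$, and a segment that goes up from $x$ and has length between $100\lambda$ and $101\lambda$. An arc without junctions lies between two arcs of length at least $200\lambda$. So the segments are disjoint and contain no junction.

Each witness lies in at most one segment, and never in its own. A loopless digraph of out-degree at most one is $3$-colorable. So we can keep a third of the segments in such a way that no kept witness lies in a kept segment. Delete the hair, delete the links and inner vertices of each kept segment, and add the corresponding links $xy$. Each remaining vertex other than the root is linked to exactly one earlier remaining vertex, so the result is a tree. Each exchange saves at least $100\lambda-75\lambda$. Now \eqref{eq.exchange} gives $n_0=O(\Delta/\lambda)$.

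\emph{Proof of (a) and (b).} Call $v$ bad if $\bar v$ lies in the piece of a bad arc. These pieces form a forest of length $O(\Delta)$ with $O(\Delta/\lambda)$ components, which gives (a).

A block is the piece of a good arc, or the union of the pieces of two consecutive good arcs. Its spine is its part in the core. The first sentence of (b) is clear. Let $X$ be as in (b). The anchors of $\bar X$ are within $46\lambda$ of one another, and none is redundant. So their tree distances are less than $200\lambda$. They are at tree distance at least $200\lambda$ from all junctions. Hence they span a path that is covered by at most two consecutive arcs, each of which contains one of the anchors and is therefore good.

\emph{Proof of (c) and (d).} Let $\gamma_T\ge0$ be the maximum of $c_\rho(I)-c_\lambda(u,v)$ over subpaths $I$ of the spine, with ends $u,v$. Let $\delta_T$ be $2\gamma_T$ plus the length of the hair of $T$. Split the blocks into $O(1)$ classes of disjoint blocks. For one class, delete all the hair of $\Gamma$ and replace each maximizing subpath by a single link. By \eqref{eq.exchange}, $\sum_T\gamma_T\le\Delta$ over the class. Thus $\sum_T\delta_T=O(\Delta)$.

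The norm $\|D_T\|$ is the length of $T$ minus $d(p,q)$. This is at most $\delta_T$, by \eqref{eq.shortcut} and $c_\lambda\le c_\rho$. Finally, (d) follows from $c_\rho(I)\le\gamma_T+c_\lambda(u,v)$, since $I$ has length at least $d(u,v)$.
\end{proof}

Suppose that the image $\bar e$ of a hyperedge lies in a block $T$. Let $u_e$ and $v_e$ be the first and last anchors of $\bar e$ along the spine, from $p$ to $q$. The \emph{span} $I_e$ is the set of spine links between them. If $D_T(S)=0$, then either $S$ cuts no link of $T$, or it cuts exactly one and that link is on the spine. Therefore
\begin{equation}\label{eq.linear}
a_{\bar e}=a_{u_ev_e}=a_{pv_e}-a_{pu_e}=\sum_{f\in I_e}a_f\qquad\text{wherever }D_T=0 .
\end{equation}
Note also that $D_T$ is integer valued, and that $\|a_e-a_{\bar e}\|\le r\rho$.

\section{Construction of a Plan}\label{sec.plans}

We give three constructions of cushions and one of moves, and then divide the hyperedges among them. Set
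\[
\alpha=\frac1{24r},\qquad\gamma=\frac1{6r},\qquad m_0=k^{1/2+\gamma},\qquad m_1=\lceil k^{1-\gamma}/B\rceil .
\]

\subsection{A cushion from a ground state}

\begin{lemma}\label{lem.ground}
Let $U_0$ consist of $m$ hyperedges of scale $\lambda$, whose union $X$ satisfies $N(X,2^{1-t}\lambda)\le2^{1.1t}n_0$ for all integers $t\ge0$. Put $\Lambda=\lambda(m/\sqrt k+n_0\sqrt k)$. Then some $G\subseteq U_0$ with $d(U_0\setminus G)\lesssim\Lambda$ has a $\frac1{20}$-cushion of cost $\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Give each $e\in U_0$ a table $g_e$ of independent standard Gaussians, indexed by the subsets of $e$ modulo complementation. Define the energy $\cE(S)=\sum_eg_e(S\cap e)$ for $S\subseteq V$.

\emph{A chaining bound.} Let $X_t$ be the centers of an optimal cover of $X$ of radius $2^{1-t}\lambda$, for $t<L$. Let $X_L=X$, where $L\ge1$ is so large that $|X|\le2^{1.1L}n_0$. Give each $v\in X_t$, $t\ge1$, a parent $v^+\in X_{t-1}$ at distance at most $6\cdot2^{-t}\lambda$. Let $m_{t,v}$ count the hyperedges that contain a descendant of $v$, so that $\sum_vm_{t,v}\le rm$.

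For $S\subseteq V$, let $S_t$ be the set of points of $X$ whose ancestor in $X_t$ belongs to $S$, and put $S_{-1}=\emptyset$. For $t\ge1$, let $F_t(S)$ count the $v\in X_t$ that $S$ separates from $v^+$, and let $M_t(S)$ be the sum of $m_{t,v}$ over these $v$. Put $M_0=m$.

The increment $\cE(S_{t-1})-\cE(S_t)$ is a centered Gaussian of variance at most $2M_t(S)$. It is determined by the \emph{pattern} of $S$ up to level $t$, that is, by $S\cap X_0$ and the separated nodes of levels $1,\dots,t$. Put $\beta_t=2^{t/2}/\sqrt k$ and
\[
Y_t=\sum_{\text{patterns}}\exp\Big(\beta_t\big(\cE(S_{t-1})-\cE(S_t)\big)-\beta_t^2M_t-\sum_{s=1}^t2sF_s\Big).
\]
Then $\E Y_t\le2^{n_0}\prod_{s\ge1}(1+e^{-2s})^{2^{1.1s}n_0}\le e^{2n_0}$. Each term is at most $Y_t$. Take logarithms, divide by $\beta_t$, and sum over $t$, using $\sum_{t\ge s}1/\beta_t\le4/\beta_s$. This gives, for all $S$,
\begin{equation}\label{eq.chain}
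\cE(\emptyset)-\cE(S)\le J(S)/2+Y,
\end{equation}
where
\[
J=2\sum_{t\ge1}\sum_{v\in X_t}\Big(\beta_tm_{t,v}+\frac{8t}{\beta_t}\Big)a_{vv^+},\qquad
Y=\beta_0m+\sum_{t\ge0}\frac{\ln Y_t}{\beta_t}.
\]
By Jensen's inequality, $\E Y\le m/\sqrt k+8n_0\sqrt k$. The function $J$ is deterministic, and
\[
\|J\|\le12\lambda\sum_{t\ge1}2^{-t}\big(2^{t/2}rm/\sqrt k+8t\,2^{0.6t}n_0\sqrt k\big)\lesssim\Lambda .
\]

\emph{The cushion.} Let $Z$ minimize $\cE+J$, with ties broken by a fixed order. Since $J$ is a cut function, $J(Z\triangle S)\le J(Z)+J(S)$. Hence
\[
W_0(S):=\cE(Z\triangle S)-\cE(Z)+J(S)\ge0 .
\]
For a set $Z'$, let $g^{Z'}$ be the translated tables, $g_e^{Z'}(P)=g_e(P\triangle(Z'\cap e))$. Put $g^*=g^Z$ and $\zeta_e=g^*_e(\emptyset)$. Then
\[
W_0(S)=J(S)+\sum_e\big(g_e^*(S\cap e)-\zeta_e\big),
\]
so lowering the entry $\zeta_e$ by $\tau$ adds $\tau a_e$ to $W_0$. Let $\theta_e=-\E\zeta_e$. Minimality gives $J(Z)\le\cE(\emptyset)-\cE(Z)$, and then \eqref{eq.chain} gives $\cE(\emptyset)-\cE(Z)\le2Y$. Therefore
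\begin{equation}\label{eq.theta}
\sum_e\theta_e=-\E\cE(Z)\le2\E Y=O(\Lambda/\lambda).
\end{equation}

For fixed $Z'$, the map $g\mapsto g^{Z'}$ is a measure-preserving involution. So the density of $g^*$ with respect to Gaussian measure, at a point $g$, is the number of sets $Z'$ that are the selected minimizer for the tables $g^{Z'}$. With $\cE$ the energy of $g$, this condition on $Z'$ reads
\[
\cE(S)-\cE(\emptyset)\ge J(Z')-J(Z'\triangle S)\qquad\text{for all }S,
\]
where the tie-breaking rule makes some of the inequalities strict. It follows that the density is nonincreasing in the entry $g_e(\emptyset)$ and nondecreasing in every other entry of $g_e$. We draw two conclusions.

First, the other entries of $g_e^*$ have nonnegative means. The sum of all entries of $g_e^*$ equals that of $g_e$ and has mean zero. So $\theta_e\ge0$, and each of these means is at most $\theta_e$. Thus $\E W_0\le J+2\sum_e\theta_ea_e$.

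Second, $\zeta_e$ is stochastically smaller than a standard Gaussian, so $\E(\zeta_e)_-=\theta_e+\E(\zeta_e)_+\le\theta_e+\frac12$. Consider the Lebesgue density $\phi$ of $g^*$ as a function of this entry. By monotonicity, $\phi(\zeta-\tau)\ge\phi(\zeta)e^{\tau\zeta-\tau^2/2}$. Hence, for $0<\tau\le1$, shifting the entry by $\tau$ changes the law by
\[
\int\big(\phi(\zeta)-\phi(\zeta-\tau)\big)_+\le\tau\E(\zeta_e)_-+\tau^2/2\le\tau(\theta_e+1).
\]
Take $\tau=\frac1{40}$. Then $40W_0$ is a $\frac1{20}$-cushion for $G=\{e:\theta_e\le1\}$. Both required bounds follow from \eqref{eq.theta}.
\end{proof}

\subsection{Cushions near a line}

On a set of dimension close to one we can do better than the square root of the number of hyperedges.

\begin{lemma}\label{lem.heavy}
Suppose that $2\le m\le k$, and that $m$ hyperedges lie in a set $X$ of diameter at most $6\lambda$ with $N(X,2^{1-t}\lambda)=O(2^{(1+\alpha)t})$ for $0\le t\le t_*$. Then they have a $\frac1{20}$-cushion of cost $\lesssim\lambda m^{1/2-1/(10r)}$.
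\end{lemma}

\begin{proof}
Link the centers of the covers for $t\le\lceil\log_2m\rceil$, level by level, and attach the vertices of the hyperedges to the last level. This gives a tree of length $\lesssim\lambda m^\alpha$. Write each hyperedge as an $r$-tuple, with repetitions if needed, and list the $rm$ entries in depth-first order. Let $j(S)$ be the number of times that this list changes sides. Then $\|j\|\lesssim\lambda m^\alpha$.

Split the list into $M=\lfloor m^{1/(3r)}\rfloor$ consecutive groups of at most $2rm/M$ entries. Obtain $\hat e$ from $e$ by replacing each entry by the first entry of its group. There are at most $M^r\le m^{1/3}$ different functions $a_{\hat e}$, each of norm $\lesssim\lambda$. By Lemma \ref{lem.dict} they have a cushion of cost $\lesssim\lambda m^{1/3}$.

A set $S$ splits at most $j(S)$ groups. So at most $2rm\,j(S)/M$ of the differences $a_e-a_{\hat e}$ are nonzero at $S$. The differences are determined by the positions of the $j(S)$ changes. Lemma \ref{lem.union}, with $Q=rm$, gives them a cushion of cost
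\[
\lesssim\lambda m^\alpha\sqrt{(m/M)\log m}\lesssim\lambda m^{1/2-1/(8r)}\sqrt{\log m}\lesssim\lambda m^{1/2-1/(10r)} .
\]
Add the two cushions.
\end{proof}

In a block, only the defect is multiplied by the square root.

\begin{lemma}\label{lem.medium}
Suppose that the images of $m$ hyperedges lie in a block $T$ of Lemma \ref{lem.structure}. Then these hyperedges have a $\frac1{20}$-cushion of cost
\[
\lesssim\lambda\log^2(2m)+\delta_T\sqrt{m\log(2m)}+m\rho .
\]
\end{lemma}

\begin{proof}
Write $a_e=l_e+b_e+(a_e-a_{\bar e})$, where $l_e=a_{pv_e}-a_{pu_e}$ and $b_e=a_{\bar e}-l_e$. We add a cushion for each of the three terms. For the last term, Lemma \ref{lem.dict} gives cost $O(rm\rho)$.

The points $u_e,v_e$ cut the spine into at most $2m+1$ segments. For a dyadic interval of segments, with ends $u$ and $v$ in this order, put $\varphi=a_{pv}-a_{pu}$. Then $\|\varphi\|\le d(u,v)$, so the norms of all these functions sum to $O(\lambda\log(2m))$. Each $l_e$ is a sum of $O(\log(2m))$ of them. Lemma \ref{lem.dict} gives cost $O(\lambda\log^2(2m))$.

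By \eqref{eq.linear}, $\sum_eb_e^2\le4mD_T$. The vector $(b_e(S))_e$ depends only on how $S$ partitions a set of $n_1\le(r+2)m+1$ marked vertices of $T$. If $D_T(S)=i\ge1$, then $S$ cuts at most $i+1$ links, so the marked vertices change sides at most $4i$ times in depth-first order. Lemma \ref{lem.union} applies with $j=D_T$ and $Q=n_1^4$, and gives the middle term.
\end{proof}

\subsection{Cancellation across scales}

Call $U'\subseteq U$ \emph{light} if, for every scale $\lambda$, every set of diameter at most $6\lambda$ contains $O(m_0)$ hyperedges of $U'$ of scale $\lambda$. The implied constant is a fixed absolute constant, which comes from Step 4 below.

\begin{lemma}\label{lem.light}
If $U'$ is light and $d(U')\ge d(U)/400$, then there is a move $y$ supported in $U'$, with leader $e$, such that $d(\supp y)=O(d_e)$ and $\|Ay\|\lesssim d_e/\sqrt k$.
\end{lemma}

\begin{proof}
\emph{Choosing a block.} Apply Lemma \ref{lem.structure} to $U'$ with $t=t_*$, so that $\rho\le\lambda/k$. By (a), the hyperedges of scale $\lambda$ that contain a bad point lie in $O(\Delta/\lambda)$ balls of radius $3\lambda$. Over all scales, those in $U'$ have total length $O(m_0\ell\log k)$. This is at most $d(U)/800$, by \eqref{eq.mst} and $k\ge B^{10}$.

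Assign each other hyperedge of $U'$ to a block of its scale that contains its image. A block $T$ receives $m_T=O(m_0)$ hyperedges, since they lie in $O(1)$ balls of radius $3\lambda$. Average the ratio $m_T^{-1/r}\delta_T/\lambda$ over the nonempty blocks of all scales, with weights $m_T\lambda$. The weights sum to at least $d(U)/800$, so the average is
\[
O\big(m_0^{1-1/r}\,\ell\log k\,/\,d(U)\big)\lesssim k^{-1/2-1/(3r)}\log k\lesssim k^{-1/2}.
\]
Fix a block $T$ whose ratio is at most the average, and write $m=m_T$, $\delta=\delta_T$ and $D=D_T$. It suffices to find a move, led by a hyperedge assigned to $T$, with $d(\supp y)=O(\lambda)$ and $\|Ay\|\lesssim m^{-1/r}\delta+\rho$.

\emph{The spans are simulated by shorter hyperedges.} Let $\Sigma$ be the union of the spans of the $m$ hyperedges. We claim that
\begin{equation}\label{eq.sigma}
\sum_{f\in\Sigma}\err_\rho(f)=O(\delta+r\rho).
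\end{equation}
If $\delta+r\rho>\lambda/4$, this holds because $T$ has length $O(\lambda)$. Assume otherwise. By \eqref{eq.linear}, each assigned $e$ satisfies
\[
\err_\lambda(u_e,v_e)\le\|a_{u_ev_e}-a_e\|\le\delta+r\rho .
\]
By (d), each span contributes $O(\delta+r\rho)$ to \eqref{eq.sigma}. Moreover, each span has length at least $d_e-\delta-r\rho\ge\lambda/4$. A minimal family of spans that covers $\Sigma$ covers no link more than twice, so it has $O(1)$ members. This proves \eqref{eq.sigma}.

\emph{Choosing two hyperedges.} Give each link $f$ of $T$ the weight
\[
w(f)=\|a_f\bone_{D\ge1}\|+\bone_{f\in\Sigma}\err_\rho(f).
\]
Where $D\ge1$ we have $\sum_{f\in T}a_f\le2D$. Together with \eqref{eq.sigma}, this gives $w(T)=O(\delta+r\rho)$.

Write each $\bar e$ as an $r$-tuple, with repetitions if needed, whose first two entries have anchors $u_e$ and $v_e$. A depth-first tour places the vertices of $T$ in $[0,2w(T)]$ so that distances in this interval dominate $w$-distances in $T$. The hyperedges become $m$ points of the cube $[0,2w(T)]^r$. If $m\ge2$, two of them, $e$ and $e'$, differ by $O(m^{-1/r}w(T))$ in every coordinate. Let $P$ be the union of the $r$ tree paths between corresponding entries. Then
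\[
w(P)\lesssim m^{-1/r}\delta+\rho,
\]
and $P$ contains both $I^+=I_e\setminus I_{e'}$ and $I^-=I_{e'}\setminus I_e$. If $m=1$, take $P=T$, $I^+=I_e$ and $I^-=\emptyset$, and omit the terms with $e'$ below.

\emph{The move.} For each link $f$, choose a set $Y_f$ that attains $\err_\rho(f)$. Put $Y^\pm=\bigcup_{f\in I^\pm}Y_f$ and
\[
y=\bone_e-\bone_{e'}-\bone_{Y^+}+\bone_{Y^-} .
\]
The members of $Y^\pm$ have length at most $\rho$, so they differ from $e$ and $e'$. Thus $y$ is a move, and we let $e$ lead it. Since $d(Y_f)\le2\|a_f\|$, we have $d(\supp y)=O(\lambda)$.

By \eqref{eq.linear}, the function
\[
a_{\bar e}-a_{\bar e'}-\sum_{f\in I^+}a_f+\sum_{f\in I^-}a_f
\]
vanishes where $D=0$. Its absolute value is at most $2\sum_{f\in P}a_f$ everywhere. So its norm is at most $2w(P)$.

Next, let $s=\sum_{f\in I^+}a_f$ and $s'=\sum_{f\in I^+}a_{Y_f}$. Then $\|s-s'\|\le\sum_{f\in I^+}\err_\rho(f)$, and
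\[
0\le s'-a_{Y^+}\le(s'-1)_+\le|s-s'|+s\,\bone_{D\ge1},
\]
because $s\le1$ where $D=0$. Hence $\|s-a_{Y^+}\|\le2w(I^+)$, and the same holds for $I^-$. Altogether, $\|Ay\|\le4w(P)+2r\rho$, as required.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem \ref{th.plan}]
Apply Lemma \ref{lem.structure} with $U'=\emptyset$, for each $t\le t_*$. Steps 1--4 are carried out at each scale $\lambda$, on the hyperedges of that scale.

\paragraph{Step 1: thick hyperedges.} By (a), the bad points for the parameter $t$ are covered by balls of radius $2^{1-t}\lambda$ whose set of centers $Z_t$ has size $O(2^t\Delta_t(\lambda)/\lambda)$. By (b), the good points in any set of diameter at most $40\lambda$ are covered by $O(2^t)$ balls of that radius.

Call $e$ \emph{thick} if, for some $t\le t_*$, more than $2^{(1+\alpha)t}$ points of $Z_t$ are within $8\lambda$ of $e$. Take a maximal family of thick hyperedges at pairwise distance more than $16\lambda$. Their $8\lambda$-neighborhoods are disjoint, so the family has $O(n_\lambda)$ members, where
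\[
n_\lambda=\sum_{t\le t_*}2^{-\alpha t}\Delta_t(\lambda)/\lambda,\qquad\sum_\lambda\lambda n_\lambda\lesssim\ell .
\]
The union $X$ of the thick hyperedges is therefore covered by $O(n_\lambda)$ sets of diameter at most $35\lambda$. For $t\le t_*$ we get
\[
N(X,2^{1-t}\lambda)\le|Z_t|+O(2^tn_\lambda)=O(2^{1.1t}n_\lambda).
\]
If there are $m$ thick hyperedges, then $|X|\le2^trm/k$ for $t>t_*$. So Lemma \ref{lem.ground} applies with $n_0=O(n_\lambda)+rm/k$. Over all scales, the cost of these cushions and the length of the hyperedges that they leave out are both
\[
\lesssim d(U)/\sqrt k+\ell\sqrt k\lesssim d(U)/\sqrt k .
\]
Discard the hyperedges that are left out. Their total length is at most $d(U)/400$, because $k\ge B^{10}$.

\paragraph{Step 2: crowded sets.} While some $m_1$ remaining hyperedges have a union $X$ of diameter at most $6\lambda$, remove them as a group. They are not thick, and every point within $2\lambda$ of $X$ is within $8\lambda$ of each of them. So $N(X,2^{1-t}\lambda)=O(2^{(1+\alpha)t})$ for $t\le t_*$, and Lemma \ref{lem.heavy} applies. Since $(1-\gamma)(1+\frac1{5r})\ge1$, we have $m_1^{-1/2-1/(10r)}\le B/\sqrt k$. The total cost of these cushions is thus $\lesssim d(U)/\sqrt k$.

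\paragraph{Step 3: bad points.} From now on use the decomposition for $t=t_*$. Discard the remaining hyperedges that contain a bad point. They lie in $O(\Delta_{t_*}(\lambda)/\lambda)$ balls of radius $3\lambda$, and each ball holds fewer than $m_1$ of them. Over all scales their length is
\[
O(k^{1-\gamma}\ell\log k/B)=O(r^2d(U)/B)\le d(U)/400 .
\]

\paragraph{Step 4: populated blocks.} Assign each remaining hyperedge to a block that contains its image. By Step 2, a block receives $O(m_1)$ hyperedges. Apply Lemma \ref{lem.medium} to each block that receives at least $m_0$. Over all scales the cost is
\[
\lesssim\frac{d(U)\log^2k}{m_0}+\ell\log k\sqrt{m_1\log k}+\frac{d(U)}k\lesssim\frac{d(U)}{\sqrt k}.
\]
The hyperedges that are left form a light family. Indeed, the good points of a set of diameter at most $6\lambda$ map into one block, and this block meets $O(1)$ blocks.

\paragraph{Step 5: moves.} While the family that is left has total length at least $d(U)/400$, take a move from Lemma \ref{lem.light} and remove its support. The family stays light. The moves have disjoint supports and satisfy (P1), and $\sum_j\|Ay_j\|\lesssim d(U)/\sqrt k$. Discard what remains at the end.

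Let $G$ consist of the hyperedges that received cushions, and let $W$ be the independent sum of these cushions. We discarded length at most $3d(U)/400$, which gives (P2). The cost bounds give (P3).
\end{proof}

\section{Strengths and Lower Bounds}\label{sec.further}

\begin{proof}[Proof of Theorem \ref{th.strength}]
Fix $j\ge0$. The maximal sets $X$ that induce $2^j$-edge-connected subhypergraphs are disjoint. The hyperedges inside such an $X$, with weights $1/s_e$, form a connector on $X$. The argument is that of \cite{BK96}. In a cut of $X$, take a crossing hyperedge of largest strength $s$. It lies in an $s$-edge-connected subhypergraph inside $X$, so at least $s$ hyperedges of strength exactly $s$ cross the cut.

Apply Theorem \ref{th.sign} with $\eta=2^{-j/2}$ to the hyperedges in $X$ with $2^j\le s_e<2^{j+1}$, and sum over $X$ and $j$. The coefficient of $a_e$ in the resulting bound is $\lesssim s_e^{-1/2}+\sum_{2^j\le s_e}2^{j/2}/s_e\lesssim s_e^{-1/2}$.
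\end{proof}

\paragraph{The dependence on $k$.} The following argument goes back to Erd\H{o}s and Spencer \cite{ES72}. Take any signing $\sigma$ of the complete graph on $k+1$ vertices, and write $\sigma(X,Y)$ for the sum of the signs between disjoint sets $X$ and $Y$. Split the vertices into two halves and let $Y$ be a random subset of the second half. By Khintchine's inequality, $\E|\sigma(\{v\},Y)|=\Omega(\sqrt k)$ for each $v$ in the first half. So $|\sigma(X,Y)|=\Omega(k^{3/2})$ for some $X$ and $Y$. Since $2\sigma(X,Y)=e_\sigma(X)+e_\sigma(Y)-e_\sigma(X\cup Y)$ and all cuts have $O(k^2)$ edges, some cut has relative imbalance $\Omega(1/\sqrt k)$.

\paragraph{The dependence on $r$.} Let $|V|=r=8k$, and take $k$ copies of the hyperedge $V$ together with a perfect matching. This hypergraph is $k$-edge-connected. In any signing, $2k$ edges of the matching have the same sign. One endpoint from each of them defines a cut of size $3k$ with imbalance at least $k$. Hence $C_r=\Omega(r)$.

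\appendix
\section{Proofs of Lemma \ref{lem.balance} and Theorem \ref{th.sign}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem.balance}]
We use the following statement, proved in \cite{KL26} for finitely supported measures. We repeat their argument to cover general measures.

\emph{Let $P$ be a probability measure with mean $\mu$ on a closed convex set $\Omega\subseteq\R^N$. If $\TV(P,P+6v_i)\le\frac13$ for $i=1,\dots,m$, then $\mu+\sum_i\sigma_iv_i\in\Omega$ for some signs $\sigma_i$.}

The case $m=0$ is clear. Otherwise let $v=v_m$, and let $P_\pm$ be the translates of $P$ by $\pm3v$. Define $P'$ on $\R^N\times\{0,1\}$ as $\frac12\max(P_+,P_-)$ on level $0$ and $\frac12\min(P_+,P_-)$ on level $1$. It is a probability measure with mean $(\mu,\beta)$, where $\beta=\frac12(1-\TV(P_+,P_-))\ge\frac13$. It is supported on the closed convex set
\[
\Omega'=\{(x,t):0\le t\le1,\ \text{both points }x+(s\pm3t)v\text{ lie in }\Omega\text{ for some }|s|\le3(1-t)\}.
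\]
Sorting two pairs of numbers does not increase their $\ell_1$ distance. So $P'$ satisfies the hypothesis for the vectors $(v_i,0)$, $i<m$. By induction, $(x,\beta)\in\Omega'$ for some $x=\mu+\sum_{i<m}\sigma_iv_i$. Then $x+sv\in\Omega$ for all $s$ in a closed subinterval of $[-3,3]$ of length at least $2$. Such an interval contains $1$ or $-1$, which proves the statement.

Now let $P$ be the law of two independent copies of $W$, let $\Omega$ be the nonnegative orthant, and let $v_e=(a_e,-a_e)/6$. The statement gives $\E W\pm A\sigma/6\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.sign}]
Let $c$ and $C\ge1$ be as in Theorem \ref{th.approx}. It suffices to prove the bound up to an absolute factor, since we can rescale $\eta$. We may then assume that $\eta\le c^2/32$. Put $\beta=1-c^2/128$ and $\eta_t=\beta^{-t/4}\eta$, and let $L$ be the first index with $\eta_L>c^2/32$.

We maintain $x\in(-1,1)^U$, starting from $0$. Write $\omega_e=1-|x_e|$ and $\Psi=\sum_e\sqrt{\omega_e}\,a_e$. In round $t=0,\dots,L-1$, group the hyperedges by the sign $s$ of $x_e$ (with $s=1$ if $x_e=0$) and by the integer $j\ge0$ for which $\beta^{j+1}<\omega_e\le\beta^j$. Apply Theorem \ref{th.approx} with parameter $\eta_t$ to each group, and add $\beta^ju_e/2$ to $x_e$. This step is smaller than $\omega_e$, so $x$ stays in $(-1,1)^U$.

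Since $\sqrt{1-z}\le1-z/2-z^2/16$ for $|z|\le\frac12$, the new value of $\sqrt{\omega_e}$ is at most
\[
\beta^{j/2}\sqrt{1-su_e/2}\le\beta^{j/2}\,(1-su_e/4-c^2/64).
\]
Multiply by $a_e$ and sum, using the bound on $|Au|$ in each group and $\eta_t\le c^2/32$. This gives $\Psi_{t+1}\le\beta^{1/2}\Psi_t+O(C/\eta_t)h$, and hence
\[
\Psi_t\le\beta^{t/2}a_U+O(C/\eta_t)h .
\]
In round $t$, the function $Ax$ changes by at most
\[
\eta_t\Psi_t+O(C/\eta_t)h\le\beta^{t/4}\big(\eta\,a_U+O(C/\eta)h\big).
\]
These changes sum to $O(\eta a_U+Ch/\eta)$. Finally, round each $x_e$ to the nearer of $\pm1$. This changes $Ax$ by at most $\Psi_L$, and $\Psi_L=O(\eta a_U+Ch)$ because $\beta^{L/4}=O(\eta)$.
\end{proof}

\end{document}
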